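\documentclass{amsart}
\usepackage{amssymb}

\newcommand{\p}{\partial}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\ep}{\varepsilon}
\newcommand{\ti}{\tilde}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}
\numberwithin{equation}{section}

\title[Travel time rigidity for analytic elastic media]{Travel time rigidity for analytic elastic media with arbitrary anisotropy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $M\subset\R^3$ be an elastic body whose stiffness tensor, divided by its density, is a real-analytic function of position. We show that the travel times of the fastest waves between boundary points determine all $21$ components of this tensor. We assume a generic condition on its $1$-jet at one boundary point where the surface is convex for some ray. Only the times near that point are used, the competing analytic medium need not be generic, and there is no diffeomorphism ambiguity. Under a generic condition on the value alone, at most two media share the data, and two can occur. For non-trapping media the same results hold with the scattering map in place of travel times, and convexity can then be traded for a condition on conjugate points.
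\end{abstract}

\maketitle

\section{An introduction, with statements of the results}

\subsection{Elastic media and their boundary data}
Let $M\subset \R^3$ be the closure of a bounded connected open set with smooth boundary. Let $\A$ be the $21$-dimensional space of quadratic forms on symmetric $3\times3$ matrices, and put $q\odot\xi=\frac12(q\xi^T+\xi q^T)$. The stiffness tensor of a material, divided by its density, is a positive definite element $a\in\A$. Its {\em Christoffel matrix} is the symmetric matrix defined by
\[ \langle\Gamma_a(\xi)q,q\rangle=a(q\odot\xi). \]
A plane wave with covector $\xi$ is polarized along an eigenvector of $\Gamma_a(\xi)$. The fastest wave, called the quasi-pressure wave, belongs to the largest eigenvalue
\[ G_a(\xi)=\max_{|q|=1}a(q\odot\xi). \]
As is usual, we work in the open set $\A_0$ of positive definite $a$ for which this eigenvalue is simple for all real $\xi\ne0$. It contains every isotropic material. For $a\in\A_0$ the function $G_a$ is analytic away from $0$. It is a maximum of uniformly positive quadratic forms in $\xi$, so its Hessian is positive definite.

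\begin{definition}
A {\bf medium} is a smooth map $a:M\to\A_0$, which we extend smoothly to a neighborhood of $M$. It is {\bf analytic} if the extension can be chosen real-analytic.
\end{definition}

Write $G(x,\xi)=G_{a(x)}(\xi)$. The {\em rays} are the trajectories of the Hamiltonian $G/2$ on the level $G=1$. They are the unit speed geodesics of the Finsler metric $F(x,v)=\max\{\xi\cdot v:G(x,\xi)\le1\}$. A medium is {\em non-trapping} if every ray leaves $M$ in finite time.

Near $\p M$ we use Euclidean boundary normal coordinates $(x',x_3)$, with $x_3>0$ inside $M$, and we let $\nu$ be the inward unit normal. For $\zeta=(x',\xi')\in T^*\p M$ put
\[ h(\zeta)=\min_{\xi_3}G(x',0,\xi',\xi_3). \]
If $h(\zeta)<1$, two covectors with $G=1$ restrict to $\zeta$. One is {\em entering} ($\dot x_3>0$) and one is {\em exiting} ($\dot x_3<0$). If $h(\zeta)=1$ there is only one, and its ray is tangent to $\p M$. We then call $\zeta$ {\em grazing}, and write $\kappa(\zeta)$ for the value of $\ddot x_3$ at the tangency.

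\begin{definition}
The {\bf travel time} $d_a(x,y)$ is the least $F$-length of a path in $M$ from $x$ to $y$. If $a$ is non-trapping and $h(\zeta)<1$, let $T(\zeta)>0$ be the first time at which the entering ray over $\zeta$ meets $\p M$ again. Let $\beta(\zeta)\in T^*\p M$ be the restriction of its covector at that time. We call $\beta$ the {\bf scattering map}.
\end{definition}

The {\em anisotropic travel time problem} asks whether $a$ can be found from $d_a|_{\p M\times\p M}$, or from $\beta$. It is the mathematical form of seismic tomography with first arrivals in a medium with no assumed symmetry.

When $G$ is quadratic in $\xi$, this is the boundary rigidity problem of Michel \cite{Mi}. That problem is solved for simple surfaces \cite{PU} and under a convex foliation condition \cite{SUV}. For analytic metrics see \cite{LSU,HV}. The Riemannian theory gives the wave speeds of isotropic elastic bodies \cite{R,SUV2}, but it does not apply to anisotropic ones. General Finsler metrics are not boundary rigid \cite{I,BI}, because canonical transformations preserve the data; see also \cite{ES}. A positive answer must therefore use the algebraic form of $G$.

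Earlier results on anisotropic media restrict the tensor or enlarge the data. De Hoop, Uhlmann and Vasy \cite{HUV} recover some parameters of a transversely isotropic medium from travel times when the others are known. From the Dirichlet-to-Neumann map of the wave equation, de Hoop, Nakamura and Zhai \cite{HNZ} recover piecewise analytic tensors that are transversely isotropic or orthorhombic with known axes. For general anisotropy they, like \cite{CNO}, take the tensor piecewise constant. The Finsler results of \cite{HILS1,HILS2} use interior sources or broken rays.

The closest work is that of de Hoop, Ilmavirta, Lassas and V\'arilly-Alvarado \cite{HILV}. They show that a generic slowness surface $\{\det(\Gamma_a(\xi)-I)=0\}$ is irreducible, so that an open piece of one sheet determines all of it. They apply this to the reconstruction of constant tensors. To our knowledge, no uniqueness theorem from boundary travel times was known for general tensors that vary continuously, even analytically.

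We now state our hypotheses.

\begin{definition}
A grazing covector $\zeta_0$ satisfies {\bf condition A} if one of the following holds.
\begin{itemize}
\item[(A1)] $\kappa(\zeta_0)<0$.
\item[(A2)] $\kappa(\zeta_0)>0$, the medium is non-trapping, and $\zeta_0=\beta(\eta_0)$ for a ray whose endpoints are not conjugate.
\end{itemize}
Fix such a $\zeta_0$, with base point $x_0$. A medium $\ti a$ has {\bf the same data} as $a$ if one of the following holds.
\begin{itemize}
\item[(D1)] $\zeta_0$ satisfies {\rm(A1)}, and $d_{\ti a}=d_a$ on $U\times U$ for some neighborhood $U$ of $x_0$ in $\p M$.
\item[(D2)] Both media are non-trapping, and their scattering maps have the same domain and the same values.
\end{itemize}
\end{definition}

Condition (A1) says that nearly tangent rays in this one direction return at once to the surface.

At a boundary point we use an orthonormal frame with $e_3=\nu$. For $a\in\A_0$ and $\zeta\in\R^2\setminus0$, let $\xi=(\zeta,\xi_3)$ minimize $G_a$ over $\xi_3$, and let $q$ be the corresponding unit eigenvector. Put
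\[ h_a(\zeta)=G_a(\xi),\qquad \ep_a(\zeta)=q\odot\xi. \]
Thus $\ep_a(\zeta)$, which is defined up to sign, is the strain of a grazing wave. Let $r=\operatorname{diag}(1,1,-1)$. The {\em mirror image} of $a$ is $\bar a(\ep)=a(r\ep r)$, and it satisfies $h_{\bar a}=h_a$. Finally, at grazing covectors of a medium we put
\[ K=\sum_{\alpha=1}^2\big(G_{\xi_\alpha}G_{\xi_3x_\alpha}-G_{x_\alpha}G_{\xi_3\xi_\alpha}\big). \]

\begin{definition}
A medium satisfies {\bf condition B} at $x_0$ if, in some frame as above, $a(x_0)$ lies in the open set of full measure $\mathcal G\subset\A_0$ constructed in Section \ref{sec:alg}. It satisfies {\bf condition C} at $x_0$ if there is no $f\in\A$ such that $K=G_{\xi_3\xi_3}\,f(\ep_{a(x_0)}(\zeta))$ for all grazing $\zeta$ over $x_0$.
\end{definition}

\begin{lemma}\label{open}
Condition A is open among grazing covectors, and condition B is open in $\p M$.
\end{lemma}
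\begin{proof}
Only (A2) needs comment. Follow backwards the ray of a grazing covector close to $\zeta_0$. It enters the interior because $\kappa>0$. It then stays close to the original ray until it crosses $\p M$ transversally. The absence of conjugacy persists.
\end{proof}

\begin{theorem}\label{main}
Let $a$ be an analytic medium, and let $\zeta_0$ be a grazing covector over $x_0$ that satisfies condition A. If $a$ satisfies condition B at $x_0$, then at most one other analytic medium has the same data as $a$, and its value at $x_0$ is the mirror image of $a(x_0)$. If $a$ also satisfies condition C at $x_0$, then no other analytic medium has the same data.
\end{theorem}

Conditions B and C involve only the $1$-jet of $a$ at $x_0$. By Theorems \ref{value} and \ref{mirror} below, both can be achieved by adding to $a$ an arbitrarily small affine function of $x$. Section \ref{sec:nec} shows that neither can be omitted. For media that are only smooth we obtain the Taylor series at $x_0$. We do not prove interior uniqueness for them.

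The plan of the proof is taken from the work of Herreros and Vargo on magnetic systems \cite{HV}. Near a grazing ray, the data isolate each normal derivative of the coefficients in turn, evaluated on an open set of tangent directions. There it is a polynomial in the direction, so it is determined, and analytic continuation does the rest. Their treatment of long rays extends the eikonal argument of Stefanov and Uhlmann \cite{SU}. The sign argument for short rays goes back to \cite{LSU}.

In elasticity the tangent directions supply only a one-parameter family of strains, on which $21$ unknowns must be read. Our first step shows that this family is rich enough.

\begin{theorem}\label{value}
There is an open semialgebraic set $\mathcal G\subset\A_0$, whose complement in $\A_0$ has measure zero, such that every $a\in\mathcal G$ has the following properties.
\begin{itemize}
\item[(i)] If $f\in\A$ and $f(\ep_a(\zeta))=0$ for $\zeta$ in an open arc of directions, then $f=0$.
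\item[(ii)] If $\ti a\in\A_0$ and $h_{\ti a}=h_a$, then $\ti a=a$ or $\ti a=\bar a$. Moreover $a\neq\bar a$.
\end{itemize}
\end{theorem}

Part (ii) says that a single shadow of the inner slowness sheet determines the tensor up to reflection. The use of irreducibility follows \cite{HILV}, although we have only a curve on the slowness surface at our disposal. The recovery of the hidden coordinate $\xi_3$ is modelled on the classical reconstruction of a surface from its branch curve \cite{Se}.

The second step applies this to the normal derivatives.

\begin{theorem}\label{jets}
Let $a$ be a smooth medium that satisfies condition A at $\zeta_0$ and condition B at $x_0$. Every medium with the same data as $a$ takes the value $a(x_0)$ or $\bar a(x_0)$ at $x_0$. Two such media with the same value at $x_0$ have the same Taylor series there.
\end{theorem}

The last step removes the reflection.

\begin{theorem}\label{mirror}
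In the situation of Theorem \ref{jets}, suppose that a medium with the same data as $a$ takes the value $\bar a(x_0)$ at $x_0$. Then $a$ fails condition C. For each fixed value $a(x_0)\in\mathcal G$, the pairs of tangential derivatives of $a$ at $x_0$ for which condition C fails form a proper affine subspace of $\A\times\A$.
\end{theorem}

\section{Theorem \ref{value}: Recovery of the stiffness from grazing waves}\label{sec:alg}

\subsection{The curve of grazing waves}
In this section we work over $\C$. The product $\langle\cdot,\cdot\rangle$ is bilinear, $q^2=\langle q,q\rangle$, and $\nu=e_3$. By unique factorization, $q\odot\xi\neq0$ determines the unordered pair of lines spanned by $q$ and $\xi$.

A {\em form of bidegree} $(i,j)$ is a polynomial that is homogeneous of degree $i$ in $\xi$ and of degree $j$ in $q$. A form of bidegree $(2,2)$ is {\em symmetric} if it is unchanged when $q$ and $\xi$ are exchanged. To $a\in\A_\C$ we associate the symmetric form
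\[ A(q,\xi)=a(q\odot\xi). \]
This identifies $\A_\C$ with the space of symmetric forms. Indeed, both spaces have dimension $21$, and the map is injective because the matrices $q\odot\xi$ fill the irreducible cubic $\det=0$.

A property of $a$ is {\em generic} if it holds on a nonempty Zariski open subset of $\A_\C$. The properties considered below define constructible sets, by Chevalley's theorem. Such a property is generic as soon as it holds on a ball.

Use coordinates $([\xi],[q])$ on $\PP^2\times\PP^2$. Let $\mathcal T$ and $\Omega$ be the tangent and cotangent bundles of the second factor. By the Euler sequence, the class of $\Gamma_a(\xi)q$ modulo $q$ is a section of $\mathcal T(2,0)$. Hence
\[ s_a=\big(\Gamma_a(\xi)q \bmod q,\ \p_{\xi_3}A\big) \]
is a section of the rank three bundle $E=\mathcal T(2,0)\oplus\OO(1,2)$. Let $C=C_a$ be its zero set. On $C$ we have $\Gamma_a(\xi)q=\lambda q$, where $\lambda$ is a holomorphic section of $\OO_C(2,0)$.

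Where $q^2\ne0$, the equations of $C$ say that $A/q^2$ is stationary in $q$ and $\xi_3$. Its value there is $\lambda$. In particular, for $a\in\A_0$ the pairs $(\xi,q)$ that define $\ep_a(\zeta)$ lie on $C$, and $\lambda=h_a(\zeta)$ at these points. We call them the {\em real grazing points}. Stationarity also gives
\begin{equation}\label{var}
\frac{d}{ds}\Big|_{s=0}h_{a+sf}(\zeta)=f(\ep_a(\zeta)).
\end{equation}

\begin{lemma}\label{smooth}
For generic $a$, the section $s_a$ is transverse to zero, and $C$ has no point with $[\xi]=[\nu]$.
\end{lemma}
\begin{proof}
At a fixed point, the components of $s_a$ are $a(q\odot\xi,p\odot\xi)$ for $p\in q^\perp$, and $2a(q\odot\xi,q\odot\nu)$. As $a$ varies, $a(q\odot\xi,\cdot)$ is an arbitrary linear functional. So the linear map $a\mapsto s_a([\xi],[q])$ has rank $3$ unless $q\odot\nu=p\odot\xi$ for some $p\in q^\perp$. In that case it has rank $2$. This happens only on the two curves
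\[ \{[\xi]=[\nu],\ q^2=0\},\qquad \{[\xi]=[q],\ \langle q,\nu\rangle=0\}. \]
Counting dimensions, a generic $s_a$ has no zero on these curves. For the same reason it has none on the rest of the surface $[\xi]=[\nu]$. Off the two curves the sections $s_a$ generate $E$, so transversality follows from generic smoothness \cite[III.10.7]{Ha}.
\end{proof}

\subsection{Forms restricted to the curve}
For a matrix $B$ put
\[ \delta_BA=\frac{d}{ds}\Big|_{s=0}A(e^{sB}q,\xi),\qquad \delta'_BA=\frac{d}{ds}\Big|_{s=0}A(q,e^{sB}\xi). \]

\begin{lemma}\label{koszul}
Suppose that $s_a$ is transverse to zero. Then $C$ is a smooth irreducible curve, and the following hold.
\begin{itemize}
\item[(i)] Each holomorphic section of $\OO_C(1,0)$ or $\OO_C(0,2)$ is the restriction of a unique form of that bidegree.
\item[(ii)] No nonzero form of bidegree $(2,1)$ or $(0,4)$ vanishes on $C$.
\item[(iii)] A form of bidegree $(2,2)$ that vanishes on $C$ equals $\delta_WA+\delta'_NA$, where $W$ is antisymmetric and $N\xi=\ell(\xi)\nu$ for a linear function $\ell$.
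\end{itemize}
\end{lemma}
\begin{proof}
Let $\mathcal I$ be the ideal sheaf of $C$. The Koszul complex of $s_a$ gives an exact sequence
\[ 0\to E_3\to E_2\to E_1\to\mathcal I(i,j)\to0, \]
where $E_k=(\Lambda^kE^*)(i,j)$. Explicitly,
\begin{align*}
E_1&=\Omega(i-2,j)\oplus\OO(i-1,j-2),\\
E_2&=\OO(i-4,j-3)\oplus\Omega(i-3,j-2),\\
E_3&=\OO(i-5,j-5).
\end{align*}
We use Bott's formula on $\PP^2$ \cite[Ch.~I, \S1]{OSS}. The bundle $\OO(k)$ has only $H^0$ if $k\ge0$, only $H^2$ if $k\le-3$, and no cohomology otherwise. The bundle $\Omega(k)$ has only $H^0$ if $k\ge2$, only $H^1$ if $k=0$, only $H^2$ if $k\le-2$, and no cohomology otherwise. By the K\"unneth formula, $E_k$ has cohomology only in the degree shown below, and a dash means that it has none.
\[
\begin{array}{c|cccccc}
(i,j)&(0,0)&(1,0)&(0,2)&(2,1)&(0,4)&(2,2)\\ \hline
E_1&-&-&-&-&-&0\\
E_2&4&4&3&-&2&-\\
E_3&4&4&4&4&-&4
\end{array}
\]
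In every column $H^1(E_2)=H^2(E_3)=0$. So $H^0(E_1)$ maps onto $H^0(\mathcal I(i,j))$, and the latter vanishes in the first five columns. This proves (ii).

In the first three columns we also have $H^k(E_k)=0$ for $k=1,2,3$, and so $H^1(\mathcal I(i,j))=0$. This proves (i). It also gives $H^0(\OO_C)=\C$. Thus $C$ is nonempty and connected, and being smooth it is irreducible.

In the last column, $H^0(E_1)=H^0(\Omega(0,2))\oplus H^0(\OO(1,0))$. The first summand consists of the functionals $\langle Wq,\cdot\rangle$ with $W$ antisymmetric. Pairing with $s_a$ gives the forms $\langle Wq,\Gamma_a(\xi)q\rangle+\ell(\xi)\p_{\xi_3}A$, which proves (iii).
\end{proof}

The forms in (iii) are the infinitesimal changes of variable that grazing waves cannot detect. We show next that such changes destroy the symmetry between $q$ and $\xi$. Let $\mathcal L$ be the three-dimensional group of invertible matrices whose first two rows are those of the identity.

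\begin{lemma}\label{twist}
For generic $a$ the following hold.
\begin{itemize}
\item[(i)] If $\delta_BA$ is symmetric, then $B$ is scalar.
\item[(ii)] If $B=L^{-1}O$ with $L\in\mathcal L$ and $O^TO=I$, and if $A(q,B\xi)$ is symmetric, then $B$ is scalar.
\end{itemize}
\end{lemma}
\begin{proof}
Part (i) asserts that a linear map on trace-free matrices is injective, so one example suffices. For $A=q^2\xi^2+\langle q,\xi\rangle^2$, the symmetry of $\delta_BA$ reads
\[ \langle Bq,q\rangle\xi^2-q^2\langle B\xi,\xi\rangle+\langle q,\xi\rangle\langle(B-B^T)q,\xi\rangle=0. \]
Taking real orthonormal $q,\xi$ shows that the symmetric part of $B$ is scalar. The equation then gives $B=B^T$.

For (ii), write $A(q,\xi)=\mathsf A(q\odot q,\xi\odot\xi)$, where $\mathsf A$ is a symmetric bilinear form on $S^2\C^3$. Let $\mathsf B$ be the operator induced by $B$ on that space. The hypothesis says that $\mathsf A(\mathsf Bv,w)=\mathsf A(v,\mathsf Bw)$. The same identity then holds for every polynomial in $\mathsf B$, and in particular for the logarithm of its unipotent part. So $\delta_{\log B_u}A$ is symmetric, where $B_u$ is the unipotent part of $B$. By (i), $B_u=I$, and $B$ is diagonalizable.

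Let $\mu_1,\mu_2,\mu_3$ be the eigenvalues of $B$. Those of $\mathsf B$ are the six products $\mu_i\mu_j$ with $i\le j$. If five of them coincide, these include $\mu_i\mu_1,\mu_i\mu_2,\mu_i\mu_3$ for some $i$, and $B$ is scalar. Otherwise at least $15-6-1=8$ of the $15$ pairs in an eigenbasis have different eigenvalues. The form $\mathsf A$ must vanish on each such pair. So each nonscalar diagonalizable $B$ confines $a$ to a subspace of codimension at least $8$. The matrices $L^{-1}O$ form a family of dimension at most $6$, so a generic $a$ avoids all these subspaces.
\end{proof}

\begin{lemma}\label{quadric}
If $a$ satisfies the conclusions of Lemmas \ref{smooth} and \ref{twist}, then no nonzero symmetric form vanishes on $C$.
\end{lemma}
\begin{proof}
Such a form equals $\delta_WA+\delta'_NA$, by Lemma \ref{koszul}. The form $\delta_NA+\delta_N'A$ is always symmetric, so $\delta_{W-N}A$ is symmetric. Hence $W-N$ is scalar. Since $\langle(W-N)e_1,e_1\rangle=0$, we get $W=N$. An antisymmetric matrix of rank at most one is zero, so $W=N=0$.
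\end{proof}

\subsection{Two further generic properties}

\begin{lemma}\label{birational}
For generic $a$, the functions $t=\xi_2/\xi_1$ and $z=\lambda/\xi_1^2$ generate the function field of $C$.
\end{lemma}
\begin{proof}
Start with a tensor $a_0$ as in Lemma \ref{quadric}. The function $t$ is not constant, by Lemma \ref{koszul}(i). The symmetric forms $q^2\xi^2$ and $\det(q,\xi,\nu)^2$ do not vanish identically on $C$. Choose a finite regular value $t_0$ of $t$ such that neither form vanishes at any point of its fiber.

For $a$ near $a_0$, this fiber consists of points $(\xi^j,q^j)$ that depend holomorphically on $a$. We normalize them so that $\xi^j=(1,t_0,*)$. Let $z_j(a)$ be the values of $z$ at these points. As in \eqref{var},
\[ dz_j(f)=f(q^j\odot\xi^j)/\langle q^j,q^j\rangle. \]
Suppose that $dz_j=dz_k$ at $a_0$, with $j\ne k$. Then $q^j\odot\xi^j$ and $q^k\odot\xi^k$ are proportional. Since the two points are distinct, $q^j$ is proportional to $\xi^k$. But $\xi^k$ lies in the plane spanned by $\xi^j$ and $\nu$, so $\det(q^j,\xi^j,\nu)=0$, contrary to the choice of $t_0$.

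Hence, for $a$ in some ball, $z$ takes distinct values on an unramified fiber of $t$. The same is then true for generic $a$, and it implies the lemma.
\end{proof}

The next lemma is used only in Section \ref{sec:mirror}. Near a point of $C$ at which $\lambda$ is a simple eigenvalue, let $G(\xi)$ denote the holomorphic branch of that eigenvalue. At such a point $q^2\ne0$, and the derivatives of $G$ are regular functions of $(\xi,\lambda)$.

\begin{lemma}\label{flex}
For generic $a$, there is a point of $C$ at which $\lambda$ is a simple nonzero eigenvalue, $G_{\xi_3\xi_3}=0$, and $G_{\xi_2\xi_3}\ne0$.
\end{lemma}
\begin{proof}
Consider the symmetric form
\[ A=q_1^2\xi_1^2-q_1^2\xi_3^2-q_3^2\xi_1^2+2q_1\xi_1(q_2\xi_2+q_2\xi_3+q_3\xi_2)+q_2^2\xi_1\xi_3+q_1q_3\xi_2^2 . \]
At $\xi=(1,t,s)$ its Christoffel matrix is
\[ \begin{pmatrix}1-s^2&s+t&t+t^2/2\\ s+t&s&0\\ t+t^2/2&0&-1\end{pmatrix}. \]
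Near $s=t=0$, the eigenvalue close to $1$ is simple and satisfies
\[ G=1-s^2+\frac{(s+t)^2}{G-s}+\frac{(t+t^2/2)^2}{G+1}. \]
Hence $G=1+2st+\frac32t^2$ up to cubic terms, and $G|_{t=0}=1+s^3+O(s^4)$. So $(G_s,G_{ss})$ has a nondegenerate zero at the origin, and $G_{st}=2$ there. This zero persists for all nearby $a$. It gives a point of $C_a$, since $G_s=\p_{\xi_3}A/q^2$.
\end{proof}

\subsection{Proof of Theorem \ref{value}}
Let $\mathcal Z$ be a nonempty Zariski open set on which the conclusions of Lemmas \ref{smooth}, \ref{twist}, \ref{birational} and \ref{flex} hold. Let $a\in\mathcal Z\cap\A_0$. An arc of real grazing points is Zariski dense in the irreducible curve $C$. So (i) follows from Lemma \ref{quadric}. If $a=\bar a$, then $A(q,r\xi)$ is symmetric, which Lemma \ref{twist}(ii) forbids. It remains to define $\mathcal G$ and to prove the first assertion of (ii).

{\bf Step 1}: {\em the set $\mathcal G$.} We use three facts from \cite[Chapters 2 and 9]{BCR}.
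\begin{itemize}
\item Sets defined by quantified polynomial inequalities are semialgebraic.
\item A semialgebraic set is a finite disjoint union of semialgebraic analytic submanifolds.
\item The critical values of a smooth semialgebraic map form a semialgebraic set of smaller dimension than the target.
\end{itemize}
The set
\[ \mathcal R=\{(a,\ti a)\in\A_0\times\A_0:h_a=h_{\ti a}\} \]
is semialgebraic. Divide it into finitely many such submanifolds, so that on each of them either $\ti a\in\mathcal Z$ everywhere or $\ti a\notin\mathcal Z$ everywhere. Let $\mathcal N$ be the closure of the set of all critical values of the first projection on these submanifolds. It has dimension at most $20$. Put
\[ \mathcal G=(\mathcal Z\cap\A_0)\setminus\mathcal N. \]

Let $a\in\mathcal G$ and $(a,\ti a)\in\mathcal R$. Let $V$ be the tangent space at this point to the submanifold that contains it. By \eqref{var}, every $(f,\ti f)\in V$ satisfies
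\begin{equation}\label{tangent}
f(\ep_a(\zeta))=\ti f(\ep_{\ti a}(\zeta))\quad\text{for all }\zeta.
\end{equation}
The first projection $V\to\A$ is onto. The second is injective, by (i). So both are isomorphisms. The second projection of the submanifold therefore contains an open set, and this forces $\ti a\in\mathcal Z$. Moreover, for every $\ti f$ there is an $f$ that satisfies \eqref{tangent}.

{\bf Step 2}: {\em the covectors.} On both $C$ and $\ti C=C_{\ti a}$, the functions $t,z$ generate the function field. They satisfy the same irreducible equation, because $z=h_a(1,t)$ at the real grazing points of both curves. So there is an isomorphism $C\cong\ti C$ that preserves $t$ and $z$ and matches the real grazing points. We use it to identify the two curves.

By Lemma \ref{smooth}, $\xi_1$ and $\xi_2$ have no common zero. So $\OO(1,0)$ is on each curve the pullback of $\OO_{\PP^1}(1)$ by $t$. We identify these bundles in such a way that $\ti\xi_1=\xi_1$ and $\ti\xi_2=\xi_2$. Then $\ti\lambda=\lambda$. By Lemma \ref{koszul}(i), $\ti\xi_3$ is a linear combination of $\xi_1,\xi_2,\xi_3$, and the three sections $\ti\xi_i$ are independent. Thus
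\[ \ti\xi=L\xi\quad\text{for some }L\in\mathcal L. \]

{\bf Step 3}: {\em the polarizations.} Let $m$ be a linear function such that $m(\ti\xi)$ is nonzero at the finitely many zeros of $\ti q^2$ on $C$. Apply \eqref{tangent} to the tensor $\ti f$ whose symmetric form is $m(q)^2m(\xi)^2$. Since the real grazing points are Zariski dense, we obtain
\[ \frac{q^2\,m(\ti q)^2}{\ti q^2}=\frac{f(q\odot\xi)}{m(\ti\xi)^2} \]
as meromorphic sections of $\OO_C(0,2)$. The left side can have poles only where $\ti q^2=0$, and the right side only where $m(\ti\xi)=0$. So the section is holomorphic. By Lemma \ref{koszul}(i), it is a quadratic form in $q$.

The squares of such functions $m$ span all quadratic forms. Hence there is a symmetric matrix $Q(q)$ of quadratic forms with
\[ \ti q\ti q^T/\ti q^2=Q(q)/q^2\quad\text{on }C. \]
The $2\times2$ minors of $Q$ vanish on $C$, so they vanish identically by Lemma \ref{koszul}(ii). Likewise $\operatorname{tr}Q=q^2$ identically. By unique factorization $Q=g\,ww^T$, where $g$ is a polynomial, $w$ is a polynomial vector, and $\deg g+2\deg w=2$. The vector $w$ is not constant, because $[\ti q]$ is not constant on $C$. Therefore $Q=(Oq)(Oq)^T$ for some matrix $O$, and the trace gives $O^TO=I$. We have shown that $[\ti q]=[Oq]$ on $C$.

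{\bf Step 4}: {\em the tensor.} On $C$ we now have
\[ \Gamma_{\ti a}(L\xi)Oq=\lambda Oq=O\Gamma_a(\xi)q. \]
The outer expressions have bidegree $(2,1)$, so they agree identically by Lemma \ref{koszul}(ii). Thus $\ti A(Oq,L\xi)=A(q,\xi)$. It follows that
\[ A(q,L^{-1}O\xi)=\ti A(Oq,O\xi) \]
is symmetric. By Lemma \ref{twist}(ii), $O=cL$ for a scalar $c$, and so $c^2LL^T=I$. The first two rows of $L$ are $e_1$ and $e_2$. Hence $c^2=1$ and the third row is $\pm e_3$. So $L=I$ or $L=r$, and $\ti A(Lq,L\xi)=A(q,\xi)$. This says that $\ti a=a$ or $\ti a=\bar a$. \qed

\section{Theorem \ref{jets}: Recovery of the jet at a boundary point}

Throughout this section $a$ satisfies conditions A and B, and $\ti a$ has the same data as $a$. Objects that belong to $\ti a$ carry a tilde.

\subsection{The values on the boundary}\label{sec:bv}
We first show that $\ti h=h$ near $x_0$. Under (D2) this holds because $\{h<1\}$ is the domain of $\beta$. Under (D1), let $c$ be a curve in $U$. Then $d_a(c(0),c(t))/t\to F(c(0),c'(0))$ as $t\downarrow0$. So the data determine $F|_{TU}$, and its dual norm is $\sqrt h$.

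By Theorem \ref{value}(ii), at each boundary point $x$ near $x_0$ the tensor $\ti a(x)$ equals $a(x)$ or its mirror image in $T_x\p M$. These two tensors are distinct. By continuity, the same alternative holds on a whole neighborhood of $x_0$ in $\p M$. This proves the first assertion of Theorem \ref{jets}.

We record a consequence. Let $\zeta$ tend to $\zeta_0$ with $h(\zeta)<1$. By Taylor's formula in $\xi_3$, at either covector over $\zeta$ we have
\begin{equation}\label{speed}
|\dot x_3|\sim\sqrt{\tfrac12G_{\xi_3\xi_3}(1-h(\zeta))},
\end{equation}
where $G_{\xi_3\xi_3}$ is evaluated at the grazing covector. Reflection does not change this number. So the ratio of the normal speeds in the two media tends to $1$.

\subsection{Rays that are close to grazing}
The two lemmas below are stated at $\zeta_0$. By Lemma \ref{open}, they hold at all nearby grazing covectors as well.

\begin{lemma}\label{short}
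Assume {\rm(A1)}. For $\zeta$ near $\zeta_0$ with $h(\zeta)<1$, the entering rays of the two media return to $\p M$ at the same point after the same time $T(\zeta)$. This time tends to $0$ as $\zeta\to\zeta_0$. Moreover $\ti\kappa(\zeta_0)=\kappa(\zeta_0)$.
\end{lemma}
\begin{proof}
Since $\kappa<0$, the $a$-ray returns transversally after a time $T\sim-2\dot x_3/\kappa$. Call its endpoints $x$ and $y$. A short ray is the unique shortest path between its endpoints, even in the extended medium. So $d_a(x,y)=T$. Also $d_a(\cdot,y)|_{\p M}$ is smooth near $x$, with differential $-\zeta$.

Assume (D1), and take a shortest path in $M$ from $x$ to $y$ for $\ti a$. It has length $T$, so it stays near $x_0$. If it passed through another boundary point $w$, then $d_a(x,w)+d_a(w,y)=T$. This would put $w$ on the $a$-ray, which is impossible. So the path is a short $\ti a$-ray.

The distance from $y$ in the extended medium $\ti a$ is smooth near $x$. On $\p M$ it is at most $d_{\ti a}(\cdot,y)=d_a(\cdot,y)$, with equality at $x$. The tangential differentials therefore agree at $x$. So this ray is the entering $\ti a$-ray over $\zeta$.

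Assume instead (D2). By compactness and non-trapping, $\ti T$ is bounded. Since $\ti\beta(\zeta)=\beta(\zeta)\to\zeta_0$, a positive limit point of $\ti T(\zeta)$ as $\zeta\to\zeta_0$ would give a periodic $\ti a$-ray in $M$. So $\ti T\to0$. Both exits are transversal, so $T$ and $\ti T$ are smooth. The first variation formula gives
\[ dT=\beta^*\alpha-\alpha=d\ti T, \]
where $\alpha$ is the canonical $1$-form of $T^*\p M$. Thus $T-\ti T$ is constant on a connected half-neighborhood of $\zeta_0$, and the constant is $0$.

In both cases, along the $\ti a$-ray we have
\[ 0=x_3(T)=\dot x_3(0)T+\tfrac12\ti\kappa T^2+o(T^2). \]
Together with \eqref{speed}, this gives $\ti\kappa=\kappa$.
\end{proof}

\begin{lemma}\label{long}
Assume {\rm(A2)}. There are an open set $D\subset\p M$ with $x_0\in\overline D$, and a smooth function $u$ near $x_0$, both depending only on $a$, with the following property. There is a smooth function $\ti u$ near $x_0$ such that
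\[ \ti G(x,d\ti u)=1,\qquad \ti u=u\ \text{ on } D. \]
The covector $d\ti u$ is exiting at points of $D$, and it restricts to $\zeta_0$ at $x_0$. Moreover $\ti\kappa(\zeta_0)=\kappa(\zeta_0)$.
\end{lemma}
\begin{proof}
Let $y_0$ be the base point of $\eta_0$, and put $T_0=T(\eta_0)$. For $\eta\in T^*_{y_0}\p M$ near $\eta_0$, let $X(\eta,t)$ be the position at time $t$ of the entering ray over $\eta$. Since $x_0$ is not conjugate to $y_0$, the map $X$ has a smooth inverse $(\eta(x),u(x))$ near $(\eta_0,T_0)$. The covector of the ray through $x$ is $du(x)$.

Let $\sigma(x)$ be the value of $\dot x_3$ on that ray at $x$. Then $\sigma(x_0)=0$. The derivative of $\sigma$ along the grazing ray, which is tangent to $\p M$, is $\kappa>0$. So near $x_0$ the set $D=\{x\in\p M:\sigma(x)<0\}$ is a half-disc with $x_0$ on its edge.

Along these rays $x_3$ is a convex function of $t$ near $T_0$. So the ray through $x\in D$ first returns to $\p M$ at $x$. That is,
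\[ \beta(\eta(x))=du|_{T_x\p M}. \]
The same equation holds for $\ti\beta$, and the exit is again transversal because $\ti h=h$. By the first variation formula, $\ti T(\eta(x))=u(x)+c$ on $D$ for a constant $c$. Define a smooth map near $x_0$ by
\[ \Theta(x)=\ti X(\eta(x),u(x)+c). \]
It carries $a$-rays to $\ti a$-rays, and it is the identity on $D$.

Put $\theta=x_3\circ\Theta$. This function vanishes on $D$, so all its tangential derivatives vanish at $x_0$. At $x\in D$, the $\ti a$-ray has $\dot x_3=\p_{x_3}\theta(x)\,\sigma(x)$. By \eqref{speed}, it follows that $\p_{x_3}\theta(x_0)=1$.

Differentiating $\theta$ twice along the grazing ray now gives $\ti\kappa=\kappa$. We also see that $d\Theta(x_0)$ is invertible. Hence $\ti X$ is a local diffeomorphism at $(\eta_0,T_0+c)$. The function $\ti u=u\circ\Theta^{-1}$ is the arrival time along these $\ti a$-rays minus $c$, and it has the stated properties.
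\end{proof}

\subsection{Proof of Theorem \ref{jets}}
Let $a_1,a_2$ have the same data as $a$, with $a_1(x_0)=a_2(x_0)$. By Section \ref{sec:bv}, they agree on a neighborhood $N$ of $x_0$ in $\p M$. Shrink $N$ so that condition B holds on it, and so that Lemma \ref{short} or Lemma \ref{long} applies on an arc of grazing covectors over each of its points. The conclusion of Theorem \ref{value}(i) is unchanged by reflection, so it holds for $a_1(x)$ when $x\in N$.

We prove by induction that all normal derivatives of $a_2-a_1$ vanish on $N$. Suppose that those of order less than $k$ do, where $k\ge1$, and put $f=\p_{x_3}^k(a_2-a_1)|_N$. First order perturbation of a simple eigenvalue gives
\begin{equation}\label{diff}
G_2-G_1=\frac{x_3^k}{k!}\,w+O(x_3^{k+1}),\qquad w(x',\xi)=f(q\odot\xi),
\end{equation}
where $q$ is the unit polarization for $a_1(x',0)$. By Theorem \ref{value}(i), it suffices to show that $w=0$ at each grazing covector of the arcs. The argument is the same for all of them, so we give it for $\zeta_0$. Let $\xi_0$ be the grazing covector of $a_1$ over $\zeta_0$, and let $v_0$ be the velocity of its ray.

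{\bf Case I}: {\em long rays, condition {\rm(A2)}.} Let $u_1,u_2$ be the functions given by Lemma \ref{long}, and put $\phi=u_2-u_1$. Subtracting the two eikonal equations gives
\begin{equation}\label{transport}
Y\phi=-(G_2-G_1)(x,du_1),\qquad Y=\int_0^1\p_\xi G_2(x,du_1+s\,d\phi)\,ds.
\end{equation}
On $D$ we have $\phi=0$. We also have $d\phi=0$ there, because $du_1$ and $du_2$ are the same exiting covector. So the normal component $Y^3$ of the vector field $Y$ is nonzero on $D$, and it tends to $0$ at $x_0$.

If $\p_{x_3}^i\phi=0$ on $D$ for all $i\le j$, then $\p_{x_3}^j(Y\phi)=Y^3\p_{x_3}^{j+1}\phi$ on $D$. Applying this for $j<k$, with \eqref{diff} and \eqref{transport}, we find that $\p_{x_3}^i\phi=0$ on $D$ for all $i\le k$. For $j=k$ we obtain
\[ Y^3\,\p_{x_3}^{k+1}\phi=-w(x',du_1)\quad\text{on }D. \]
Since $\phi$ is smooth near $x_0$, the left side tends to $0$ there. Hence $w(x_0,\xi_0)=0$.

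{\bf Case II}: {\em short rays, condition {\rm(A1)}.} Suppose that $w(x_0,\xi_0)\ne0$. After exchanging $a_1$ and $a_2$ if necessary, we may assume that it is positive. Then $G_2>G_1$ near $(x_0,\xi_0)$ when $x_3>0$.

Let $(x,v)$ be close to $(x_0,v_0)$, with $x_3>0$. Choose $\xi$ with $G_2(x,\xi)=1$ and $\xi\cdot v=F_2(x,v)$. This covector is close to $\xi_0$, so $G_1(x,\xi)<1$. It follows that $F_1(x,v)>F_2(x,v)$.

Now take $\zeta$ close to $\zeta_0$ with $h(\zeta)<1$. The short $a_1$-ray over $\zeta$ has $F_2$-length less than $T(\zeta)$. By Lemma \ref{short}, its endpoints are joined by a short $a_2$-ray of $F_2$-length $T(\zeta)$. That ray is minimizing, which is a contradiction.

This completes the induction. Tangential differentiation on $N$ then shows that the full Taylor series agree at $x_0$. \qed

\section{Theorem \ref{mirror}: Exclusion of the mirror image}\label{sec:mirror}

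\subsection{Proof of Theorem \ref{mirror}}
At a grazing covector $G_{\xi_3}=0$, and Hamilton's equations give
\begin{equation}\label{kappa}
4\kappa=K-G_{x_3}G_{\xi_3\xi_3}.
\end{equation}
Suppose that $\ti a(x_0)=\bar a(x_0)$. By Section \ref{sec:bv}, near $x_0$ we have
\[ \ti G(x',0,\xi',\xi_3)=G(x',0,\xi',-\xi_3). \]
At the grazing covectors of the two media over the same $\zeta$, it follows that $\ti K=-K$ and $\ti G_{\xi_3\xi_3}=G_{\xi_3\xi_3}$.

We next compare the terms $G_{x_3}$. The covector with coordinates $\xi$ is the Euclidean vector $\xi_1\nabla x_1+\xi_2\nabla x_2+\xi_3\nu$. Along a normal line, $\nu$ is constant and the vectors $\nabla x_\alpha$ remain orthogonal to it. So at a grazing covector over $x_0$,
\[ G_{x_3}=(\p_\nu a)(\ep)+J,\qquad \ep=\ep_{a(x_0)}(\zeta), \]
where $J$ is the derivative of $G_{a(x_0)}$ in the tangential direction $\sum_\alpha\xi_\alpha\p_{x_3}\nabla x_\alpha$. By stationarity in $\xi_3$, the term $J$ equals the corresponding derivative of $h$. So it is the same for both media. The grazing strain of $\ti a$ is $r\ep r$. Therefore
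\[ G_{x_3}-\ti G_{x_3}=f(\ep),\qquad f=\p_\nu a-\overline{\p_\nu\ti a}\in\A. \]

By Lemmas \ref{short} and \ref{long}, $\ti\kappa=\kappa$ on an arc of grazing covectors over $x_0$. On that arc, \eqref{kappa} gives
\[ 2K=G_{\xi_3\xi_3}f(\ep). \]
Both sides are analytic in $\zeta$, so the identity holds on the whole grazing circle. Thus condition C fails.

For the second assertion, choose coordinates on $\p M$ that are Euclidean to first order at $x_0$. Let $\hat a(x')$ be the tensor $a(x',0)$ written in the orthonormal frame obtained from the coordinate frame by the Gram--Schmidt process. Then
\[ G(x',0,\xi)=G_{\hat a(x')}(\xi)+O(|x'|^2). \]
Put $b_\alpha=\p_{x_\alpha}\hat a(0)$. It differs from the tangential derivative of $a$ by a term that depends only on $a(x_0)$ and $\p M$. The function $K$ is linear in $(b_1,b_2)$, so the pairs for which condition C fails form a linear subspace.

To see that this subspace is proper, take $b_1=0$ and $b_2=a(x_0)$. Then $K=-G\,G_{\xi_2\xi_3}$. If condition C failed, we would have
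\[ -G\,G_{\xi_2\xi_3}=G_{\xi_3\xi_3}\,f(q\odot\xi)/q^2 \]
at the real grazing points of $C$. By irreducibility, this would hold at every point of $C$ where $\lambda$ is simple. It is false at the point given by Lemma \ref{flex}. \qed

\subsection{Proof of Theorem \ref{main}}
Consider the analytic media with the same data as $a$. By Theorem \ref{jets}, each takes one of the two values $a(x_0)$ and $\bar a(x_0)$ at $x_0$. Two of them with the same value have the same Taylor series at $x_0$. By analytic continuation, they agree on the connected set $M$. So there is at most one besides $a$, and its value at $x_0$ is $\bar a(x_0)$. If condition C holds, Theorem \ref{mirror} excludes it. \qed

\subsection{Why conditions B and C are needed}\label{sec:nec}
In an isotropic medium, $G=c_p(x)^2|\xi|^2$ depends only on the pressure speed $c_p$. The shear speed can be changed without affecting any ray. So infinitely many analytic media share the data, and some condition such as B is necessary.

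For condition C, let $M$ lie in the half-space $x_3\ge0$ and coincide with it near the origin. Take any $a_0\in\mathcal G$, and put
\[ a=(1+x_3)a_0,\qquad \ti a=(1+x_3)\bar a_0. \]
These analytic media are different. Here $K=0$ and $G_{x_3}>0$, so by \eqref{kappa} every grazing covector at the origin satisfies (A1).

The half-turn about the $x_3$-axis is the map $-r$, and it carries $a$ to $\ti a$. Both media are invariant under horizontal translations, and travel times are symmetric. For boundary points $x,y$ near the origin we therefore have
\[ d_{\ti a}(x,y)=d_a(-x,-y)=d_a(y,x)=d_a(x,y). \]
So the second medium allowed by Theorem \ref{main} does occur, for every boundary value in $\mathcal G$. Condition C asks for enough lateral variation to tell a horizontally layered medium from its mirror image.

\begin{thebibliography}{HILS2}

\bibitem[BCR]{BCR} J. Bochnak, M. Coste and M.-F. Roy, {\em Real Algebraic Geometry}, Springer, 1998.

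\bibitem[BI]{BI} D. Burago and S. Ivanov, {\em Boundary distance, lens maps and entropy of geodesic flows of Finsler metrics}, Geom. Topol. 20 (2016).

\bibitem[CNO]{CNO} C. C\^arstea, G. Nakamura and L. Oksanen, {\em Uniqueness for the inverse boundary value problem of piecewise homogeneous anisotropic elasticity in the time domain}, Trans. Amer. Math. Soc. 373 (2020).

\bibitem[ES]{ES} N. Eptaminitakis and P. Stefanov, {\em Scattering rigidity for Hamiltonian systems with an application to Finsler geometry}, arXiv:2603.06877.

\bibitem[Ha]{Ha} R. Hartshorne, {\em Algebraic Geometry}, Springer, 1977.

\bibitem[HV]{HV} P. Herreros and J. Vargo, {\em Scattering rigidity for analytic Riemannian manifolds with a possible magnetic field}, arXiv:0910.4189.

\bibitem[HILS1]{HILS1} M. de Hoop, J. Ilmavirta, M. Lassas and T. Saksala, {\em Determination of a compact Finsler manifold from its boundary distance map and an inverse problem in elasticity}, Comm. Anal. Geom. 31 (2023).

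\bibitem[HILS2]{HILS2} M. de Hoop, J. Ilmavirta, M. Lassas and T. Saksala, {\em A foliated and reversible Finsler manifold is determined by its broken scattering relation}, Pure Appl. Anal. 3 (2021).

\bibitem[HILV]{HILV} M. de Hoop, J. Ilmavirta, M. Lassas and A. V\'arilly-Alvarado, {\em Reconstruction of anisotropic stiffness tensors from partial data around one polarization}, arXiv:2307.03312.

\bibitem[HNZ]{HNZ} M. de Hoop, G. Nakamura and J. Zhai, {\em Unique recovery of piecewise analytic density and stiffness tensor from the elastic-wave Dirichlet-to-Neumann map}, SIAM J. Appl. Math. 79 (2019).

\bibitem[HUV]{HUV} M. de Hoop, G. Uhlmann and A. Vasy, {\em Recovery of material parameters in transversely isotropic media}, Arch. Ration. Mech. Anal. 235 (2020).

\bibitem[I]{I} S. Ivanov, {\em Local monotonicity of Riemannian and Finsler volume with respect to boundary distances}, Geom. Dedicata 164 (2013).

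\bibitem[LSU]{LSU} M. Lassas, V. Sharafutdinov and G. Uhlmann, {\em Semiglobal boundary rigidity for Riemannian metrics}, Math. Ann. 325 (2003).

\bibitem[Mi]{Mi} R. Michel, {\em Sur la rigidit\'e impos\'ee par la longueur des g\'eod\'esiques}, Invent. Math. 65 (1981).

\bibitem[OSS]{OSS} C. Okonek, M. Schneider and H. Spindler, {\em Vector Bundles on Complex Projective Spaces}, Birkh\"auser, 1980.

\bibitem[PU]{PU} L. Pestov and G. Uhlmann, {\em Two dimensional compact simple Riemannian manifolds are boundary distance rigid}, Ann. of Math. 161 (2005).

\bibitem[R]{R} L. Rachele, {\em An inverse problem in elastodynamics: uniqueness of the wave speeds in the interior}, J. Differential Equations 162 (2000).

\bibitem[Se]{Se} B. Segre, {\em Sulla caratterizzazione delle curve di diramazione per i piani multipli generali}, Mem. R. Accad. d'Italia 1 (1930).

\bibitem[SU]{SU} P. Stefanov and G. Uhlmann, {\em Local lens rigidity with incomplete data for a class of non-simple Riemannian manifolds}, J. Differential Geom. 82 (2009).

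\bibitem[SUV]{SUV} P. Stefanov, G. Uhlmann and A. Vasy, {\em Local and global boundary rigidity and the geodesic X-ray transform in the normal gauge}, Ann. of Math. 194 (2021).

\bibitem[SUV2]{SUV2} P. Stefanov, G. Uhlmann and A. Vasy, {\em Local recovery of the compressional and shear speeds from the hyperbolic DN map}, Inverse Problems 34 (2018).

\end{thebibliography}

\end{document}
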